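\documentclass[oneside,reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\p{\partial}\def\e{\varepsilon}\def\vt{\vartheta}\def\vp{\varphi}
\def\ld{\lambda}\def\Ld{\Lambda}\def\R{\mathbb R}\def\T{\mathbb T}
\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cA{\mathcal A}\def\cO{\mathcal O}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cJ{\mathcal J}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\sH{\mathsf H}

\begin{document}
\title[Unsteady jets and cavities]{Well-posedness and stability of unsteady incompressible jet and cavitational flows}
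\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the time-dependent free boundary problem for a plane irrotational ideal fluid which separates from the two edges of a nozzle or an obstacle. Under the Taylor sign condition, we prove local existence, uniqueness and continuous dependence for smooth compatible data, with the Kutta condition at the edges. The walls may be curved, and no symmetry, smallness or analyticity of the data is assumed. We also prove that the steady flows satisfying the sign condition are linearly stable, with decay of the local energy, whenever the curvature of the free streamlines decreases downstream. This monotonicity holds for every cavitational flow and every symmetric jet whose speed is largest on the free boundary.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the free boundary problem
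\begin{equation}\label{euler}
\left\{\begin{array}{ll}
\Delta\Phi=0&\text{in }\Omega(t),\\
\p_n\Phi=0&\text{on the fixed walls},\\
\p_n\Phi=\mathcal V,\quad \Phi_t+\frac12|\nabla\Phi|^2+P=\frac12&\text{on }\Gamma(t).
\end{array}\right.
\end{equation}
Here $\Omega(t)\subset\R^2$ is the fluid domain, $\p_n$ is the outer normal derivative, and $\mathcal V$ is the normal velocity of the free boundary $\Gamma(t)$. The external pressure $P$ is given and may be zero. The free boundary consists of two infinite curves attached to the edges of a nozzle or an obstacle. We impose the \emph{Kutta condition}: $\Gamma(t)$ leaves the edges tangentially, and the velocity is bounded there.

The steady solutions of \eqref{euler} are the jets and cavities of Helmholtz and Kirchhoff. Their existence and uniqueness were studied first by conformal mapping (see \cite{BZ,G2}), and then by the variational method of Alt, Caffarelli and Friedman \cite{ACF}. Cheng and Du \cite{CD} extended that method to flows with vorticity, and Li, Shi, Tang and Xie \cite{LSTX} to compressible rotational jets. Uniqueness of asymmetric jets was recently studied by Cheng and Gu \cite{CG}. All of these results concern the steady equations. They leave two questions open: whether the evolution problem is well posed, and whether a disturbed flow returns to the steady one.

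Both questions are classical. Special or approximate unsteady cavities were found by von K\'arm\'an \cite{vK} and Gilbarg \cite{G1}. Ablow and Hayes \cite{AH} derived the linearized free boundary conditions. They and Fox and Morgan \cite{FM} examined the normal modes of several explicit flows, and Wang \cite{Wa} developed a perturbation theory for unsteady cavities. To the best of our knowledge, there is no earlier existence theorem for the nonlinear initial value problem with separation from an edge, and no stability theorem for a general class of walls.

On the other hand, the initial value problem is well understood when the free boundary does not meet the walls. It is well posed under the Taylor sign condition \cite{Wu,La,Li}, and can be ill posed without it \cite{Eb}. For a free boundary meeting a wall at an angle, see the a priori estimates of de Poyferr\'e \cite{dP}, the theorem of Ming and Wang \cite{MW} on capillary waves with acute angles, and the linear theory of Lannes and Ming \cite{LM}. Free boundaries with corners and cusps are treated in \cite{Wu2,CEG}. Problem \eqref{euler} differs from these in three ways. New particles enter the free boundary at the edges, and the potential they carry is determined only by the Kutta condition, which is nonlocal. The velocity gradient and the Taylor coefficient are of size $r^{-1/2}$ at distance $r$ from an edge. Finally, the Taylor coefficient tends to zero downstream.

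Our first purpose is to prove that \eqref{euler} is locally well posed under the Taylor sign condition, for both jets and cavities (Theorem \ref{th1}). Our second purpose is to prove linear stability (Theorem \ref{th2}). If $K$ is the curvature of the steady free streamlines as a function of the arc length $\ell$, then the perturbation potential $\phi$ and the normal displacement $\zeta$ satisfy
$$\frac d{dt}\Big(\int_\Omega|\nabla\phi|^2+\int_\Gamma K\zeta^2\,d\ell\Big)\le\int_\Gamma K'(\ell)\,\zeta^2\,d\ell .$$
Brillouin's condition, that the speed is largest on the free boundary, implies $K'\le0$ for all cavities and all symmetric jets. The local energy then decays. The results are for irrotational flow, and we do not claim nonlinear stability for all time.

The proofs use Levi-Civita's parametrization, in which the Taylor coefficient becomes a bounded positive weight on a circle. In this variable the Kutta condition is the vanishing of two Fourier coefficients, and it cancels the singular term in the energy estimate. Several standard tools are borrowed: Alinhac's good unknown \cite{Al}, used with a Nash--Moser iteration as in \cite{La}; approximate inverses \cite{Ze}, in an iteration like that of \cite{SR}; and Kato's theory of linear evolution equations \cite{Ka}. Section 2 treats a general linear problem, and Section 3 applies it to the flows.

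\section{A linear problem with the Kutta condition}

\subsection{The function spaces}
For $x\in\R$ define $\vt\in(0,\pi)$, $\xi$, $s$ and $R$ by
$$\xi=\tanh x=-\cos\vt,\qquad s=\sech x=\sin\vt,\qquad R=\p_x=s\p_\vt=s^2\p_\xi .$$
Functions of $x$ are regarded as even or odd functions of $\vt\in\T=\R/2\pi\mathbb Z$, as indicated by the subscripts $e$ and $o$. Thus $\xi$ is even and $s$ is odd. We call $\vt=0,\pi$ the \emph{edges}. Let $\sH$ be the Hilbert transform, with $\sH\cos j\vt=\sin j\vt$, and let $|D|=\p_\vt\sH$.

The translations $\tau_y$ in $x$ act on $\T$ as M\"obius maps. They form a strongly continuous group on each Sobolev space $H^j=H^j(\T)$, with generator $R$. On even functions they commute with $\sH$ and preserve $\int\vp|D|\vp\,d\vt$.

Fix $t_0>0$, let $I=[-t_0,T]$, and write $\p^\alpha=\p_t^{\alpha_1}R^{\alpha_2}$. For an integer $j\ge0$, let $\cH^j$ be the space of real functions $f$ such that $\p^\alpha f\in C(I;H^j)$ for every $\alpha$. Its norms are
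$$|f|_k=\sum_{|\alpha|\le k}\sup_I\|\p^\alpha f\|_{H^j};$$
the index $j$ will be clear from the space. Let $\cO^j$ be the space of functions with $\p^\alpha f=O(s^j)$ for every $\alpha$. A subscript $0$ on a space means that its elements vanish for $t\le0$. Applying the Landau--Kolmogorov inequality to $(t,y)\mapsto\tau_yf(t)$ on $I\times[-1,1]$ gives
\begin{equation}\label{interp}
|f|_l^{\,m-k}\le C|f|_k^{\,m-l}|f|_m^{\,l-k},\qquad k\le l\le m,
\end{equation}
with $C$ independent of $T>0$.

A map $F(u)$, or a family of linear maps $F(u)f$, is \emph{tame} if for some $r$ and all $k$,
$$|F(u)|_k\le C_k(1+|u|_{k+r}),\quad\text{respectively}\quad |F(u)f|_k\le C_k(|f|_{k+r}+|u|_{k+r}|f|_r),$$
locally uniformly with respect to the norm $|u|_r$. Compositions of tame maps are tame. We use the following tame operations.
\begin{itemize}
\item[(H1)] Products and composition with smooth functions in $\cH^j$, $j\ge1$. This follows from the Leibniz and chain rules and \eqref{interp}.
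\item[(H2)] $\sH:\cH^j_e\to\cH^j_o$ and $\p_\vt:\cH^{j+1}\to\cH^j$. Conversely, $f,f_\vt\in\cH^j$ implies $f\in\cH^{j+1}$.
\item[(H3)] Multiplication by $s$ from $\cH^j$ to $\cH^{j+1}$, since $(sf)_\vt=Rf-\xi f$. Hence $\cO^j\subset\cH^j$, with either parity.
\item[(H4)] Division by $s$ from $\cH^{j+1}$ to $\cH^j$, for functions vanishing at the edges. This is Hardy's inequality.
\item[(H5)] Division by $\xi^n$ in $\cH^j$, for functions that are $O(x^n)$ as $x\to0$. Indeed $R$ does not degenerate at $x=0$.
\end{itemize}

The linear problem for $U=(\vp,\zeta)$, with $\vp$ even and $\zeta$ odd, is
\begin{equation}\label{lin}
LU=U_t+AU=f,\qquad AU=\Big(B\vp_\xi+\sigma\beta\frac\zeta s,\ \ B\zeta_\xi+c\zeta-\beta\frac{|D|\vp}s\Big).
\end{equation}
We assume that the coefficients $a=(B,\beta,\sigma,c)$ satisfy, for some $c_0>0$,
\begin{equation}\label{coef}
B,\beta\in\cH^3_e,\qquad \sigma,c\in\cH^1_e,\qquad \sigma\ge c_0,\qquad \xi B\le-c_0\ \text{ at the edges}.
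\end{equation}
The last condition says that the transport field points inward at both edges. We look for $U$ in $\cY$ when $f$ is in $\cZ$, where
$$\cY=\{U\in\cH^5_e\times\cH^5_o:\ |D|\vp=\zeta_\vt=0\text{ at the edges}\},\qquad \cZ=\cH^3_e\times\cH^3_o .$$

\subsection{Energy estimates}
Let $E=H^{1/2}_e\times L^2_o$. At each time we give it the inner product with norm
$$\|U\|^2=(U,U)=\int_\T\big(\vp|D|\vp+\sigma\zeta^2\big)\,d\vt+\Big(\int_\T s^2\vp\,d\vt\Big)^2 .$$
Write $v=\vp_\xi=\sum_{j\ge0}v_j\cos j\vt$. Computing $\sH(sv)$ term by term gives
\begin{equation}\label{kutta}
|D|\vp=s\,\sH v-v_0\cos\vt-\tfrac12v_1 .
\end{equation}
So for $v\in L^2$ we have $|D|\vp/s\in L^2$ if and only if $v_0=v_1=0$, and in that case $|D|\vp/s=\sH v$. This is the linear Kutta condition. Define
$$E_1=\{U\in E\cap (H^1)^2:\ U_\xi\in E,\ v_0=v_1=0\},\qquad E_2=\{U\in E_1:\ R^2U\in E\},$$
with $\|U\|_{E_1}=\|U\|+\|U_\xi\|$ and $\|U\|_{E_2}=\|U\|_{E_1}+\|R^2U\|$.

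For $U\in E_1$, Hardy's inequality gives $\zeta/s^2\in L^2$ and $\zeta/s\in H^1$. Therefore
\begin{equation}\label{cpt}
U\mapsto U\quad\text{and}\quad U\mapsto(\zeta/s,\ |D|\vp/s)\quad\text{are compact from $E_1$ to $E$.}
\end{equation}
Since $H^1$ functions are multipliers on $E$, the operator $A:E_1\to E$ is bounded.

The group $\tau_y$ is strongly continuous on $E$, $E_1$ and $E_2$, because the condition $(\sH\vp)_\xi\in L^2$ is invariant. We have $[R,\p_\xi]=2\xi\p_\xi$ and $R(1/s)=\xi/s$. Hence a $j$-fold commutator $A^{(j)}$ of $A$ with $\p_t$ and $R$ consists of the same terms as $A$ with differentiated coefficients, and
\begin{equation}\label{comm}
\|A^{(j)}U\|\le C_j|a|_j\|U\|_{E_1}.
\end{equation}
In this subsection the constants depend only on $c_0$, $t_0$ and $|a|_1$.

\begin{lemma}\label{l1}
$(AU,U)\ge-C\|U\|^2$ for every $U\in E_1$.
\end{lemma}
\begin{proof}
The two coupling terms contribute $\pm\int\sigma\beta\zeta|D|\vp/s$ and cancel. The term with $c$ is $O(\|U\|^2)$. So is the contribution of the last part of the inner product, after one integration by parts. It remains to treat the two transport terms.

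Write $B=B_1+sd$, where $B_1$ is affine in $\xi$ and agrees with $B$ at the edges. Then $d\in H^2$, and by \eqref{kutta},
$$\int_\T B\vp_\xi|D|\vp=\int_\T sB_1\,v\,\sH v+\int_\T d\,\vp_\vt|D|\vp .$$
The Kutta condition gives
\begin{equation}\label{freq}
v\,\sH v=\frac12\sum_{j,l\ge2}v_jv_l\sin(j+l)\vt ,
\end{equation}
which contains only frequencies at least $4$. Since $sB_1$ has frequencies at most $2$, the first integral vanishes. If $\vp=\sum\vp_j\cos j\vt$, then $\vp_\vt|D|\vp=-\frac12\sum jl\vp_j\vp_l\sin(j+l)\vt$. So the second integral is bounded in absolute value by
$$C\sum_{m\ge1} m|\hat d(m)|\sum_jj\vp_j^2\le C\|d\|_{H^2}\|U\|^2 .$$
Finally, $\zeta=o(s^{3/2})$ at the edges, so
\begin{equation}\label{zeta}
2\int_0^\pi\sigma B\zeta\zeta_\xi\,d\vt=-\int_0^\pi\Big(\frac{\sigma B}s\Big)_\vt\zeta^2\,d\vt,\qquad \Big(\frac{\sigma B}s\Big)_\vt=\frac{R(\sigma B)+\xi\sigma B}{s^2}.
\end{equation}
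The function $R(\sigma B)$ is bounded in $H^1$. It vanishes at the edges, because $R(\sigma B)/s\in L^2$. By \eqref{coef}, the last numerator is negative in a fixed neighborhood of the edges. Thus $(\sigma B/s)_\vt\le C$, and the lemma follows.
\end{proof}

The coefficient $B$ has zeros between the edges, so $A$ is not elliptic. We therefore regularize it by $A_\e=A-\e R^2$, $0\le\e\le1$.

\begin{lemma}\label{l2}
For $U\in E_2$, uniformly in $\e$,
\begin{align}
(A_\e U,U)&\ge\tfrac\e2\|RU\|^2-C\|U\|^2,\label{acc}\\
\|U\|_{E_1}+\e\|R^2U\|&\le C\big(\|A_\e U\|+\|RU\|+\|U\|\big).\label{ell}
\end{align}
\end{lemma}
\begin{proof}
The invariance of $\int\vp|D|\vp$ and integration by parts give
\begin{equation}\label{skew}
|(RU,W)+(U,RW)|\le C\|U\|\|W\| .
\end{equation}
Together with Lemma \ref{l1}, this proves \eqref{acc}. Next we use the identity
\begin{equation}\label{recover}
\p_\xi=(B^2+s^4)^{-1}\big(B\cdot B\p_\xi+s^2R\big).
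\end{equation}
By \eqref{cpt} and Ehrling's lemma, $\|AU-BU_\xi\|\le\delta\|U\|_{E_1}+C_\delta\|U\|$ for every $\delta>0$. This and \eqref{recover} prove \eqref{ell} for $\e=0$.

If also $RU\in E_1$, then \eqref{skew}, \eqref{comm} and Lemma \ref{l1} give
$$-(AU,R^2U)\ge(ARU,RU)-C\|U\|_{E_1}\|RU\|\ge-C\|U\|_{E_1}\|RU\| .$$
The outer inequality extends to $E_2$ by mollifying with the group $\tau_y$. Hence
$$\|AU\|^2+\e^2\|R^2U\|^2\le\|A_\e U\|^2+C\|U\|_{E_1}\|RU\|,$$
and \eqref{ell} follows from the case $\e=0$.
\end{proof}

\subsection{Existence and regularity of the solution}

\begin{lemma}\label{l3}
If $\e>0$ and $\varrho$ is large, then $A_\e+\varrho:E_2\to E$ is an isomorphism at each time.
\end{lemma}
\begin{proof}
Lemma \ref{l2} gives $\|U\|_{E_2}\le C_\e\|(A_\e+\varrho)U\|$. The conditions \eqref{coef} define a convex set. By the method of continuity, it is enough to treat $a=(-\xi,0,1,0)$. Then $A_\e$ acts on each component as $-\sinh x\cosh x\,\p_x-\e\p_x^2$. By \eqref{cpt}, it has closed range and the same index as $A_\e+\varrho$. We show that this index is nonnegative.

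Take a right side in $C_c^\infty(\R)$. Such functions are dense in $L^2_o$ and in $H^{1/2}_e$. The ordinary differential equation has a two-parameter family of solutions. For large $|x|$ their derivatives are multiples of $\exp(-\sinh^2x/2\e)$, so each solution is constant to infinite order at each edge.

For the component $\zeta$, we choose the two parameters so that both edge values vanish. Thus the operator is onto. For the component $\vp$, first drop the conditions $v_0=v_1=0$. The range is still closed, so the operator is onto, and its kernel has dimension two. Restoring the two conditions gives index zero.
\end{proof}

Put $\|f\|_k=\sum_{|\alpha|\le k}\sup_I\|\p^\alpha f\|$ and, for $k\ge1$,
$$Y_k(t)=\sum_{|\alpha|\le k}\|\p^\alpha U(t)\|+\sum_{|\alpha|<k}\|\p^\alpha U(t)\|_{E_1}.$$

\begin{proposition}\label{p1}
Let $f$ vanish for $t\le0$, with all $\|f\|_k$ finite. Then \eqref{lin} has a unique solution that vanishes for $t\le0$ and has $\p^\alpha U\in C(I;E_1)$ for all $\alpha$. Moreover,
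\begin{equation}\label{tame0}
\sup_IY_k\le e^{c_k(1+T)}\big(\|f\|_k+|a|_k\|f\|_1\big),\qquad c_k=c_k(c_0,t_0,|a|_1).
\end{equation}
\end{proposition}
\begin{proof}
{\bf Step 1.} Fix $\e>0$ and let $L_\e=\p_t+A_\e$. By \eqref{acc} and Lemma \ref{l3}, $-A_\e(t)$ generates a quasi-contraction semigroup for a norm that is Lipschitz in $t$. Its domain $E_2$ is independent of $t$, and $A_\e$ is smooth in $t$. For such a family, Kato's theorem (\cite{Ka}, \cite[Chapter 5]{Pa}) gives for each $f\in C^1(I;E)$ a unique solution of $L_\e U=f$ in $C^1(I;E)\cap C(I;E_2)$ with zero initial value. The same holds after adding to $A_\e$ a smooth family of bounded operators.

After multiplying $U$ by an exponential in $t$, we may assume that $A_\e$ is invertible. Solve
$$W_t+\big(A_\e-A_\e'A_\e^{-1}\big)W=f_t-A_\e'A_\e^{-1}f$$
with zero initial value. Then $A_\e^{-1}(f-W)$ has time derivative $W$, so it equals $U$. Thus $U_t=W$ solves a problem of the same type. By induction, $U\in C^\infty(I;E_2)$. Hence $L_\e$ is an isomorphism between the Fr\'echet spaces of smooth functions vanishing for $t\le0$ with values in $E_2$ and in $E$.

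The operators $L^y=\tau_yL_\e\tau_{-y}$ depend smoothly on $y$, and their inverses $\tau_yL_\e^{-1}\tau_{-y}$ are equicontinuous for $|y|\le1$. We have
$$\tau_yU-U=(L^y)^{-1}\big(\tau_yf-f-(L^y-L^0)U\big).$$
Dividing by $y$ and letting $y\to0$ shows that $RU\in C^\infty(I;E_2)$ and $L_\e RU=Rf-[R,A]U$. Repeating the argument gives $\p^\alpha U\in C(I;E_2)$ for all $\alpha$.

{\bf Step 2.} Let $\Theta_k=\|f\|_k+\sum_{j=2}^k|a|_j\sup Y_{k+1-j}$. Since $R^2$ commutes with $\p^\alpha$, \eqref{comm} gives
$$\|L_\e\p^\alpha U\|\le C\Theta_k\quad(|\alpha|<k),\qquad \|L_\e\p^\alpha U\|\le C(Y_k+\Theta_k)\quad(|\alpha|=k).$$
The first bound and \eqref{ell} imply $Y_k\le C\sum_{|\alpha|\le k}\|\p^\alpha U\|+C\Theta_k$. Now \eqref{acc} and Gronwall's inequality give $\sup Y_k\le e^{C(1+T)}\Theta_k$. By \eqref{interp},
$$|a|_j\|f\|_{k+1-j}\le C\big(|a|_1\|f\|_k+|a|_k\|f\|_1\big),\qquad |a|_j|a|_{k+1-j}\le C|a|_1|a|_k .$$
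Induction on $k$ proves \eqref{tame0}, uniformly in $\e$.

{\bf Step 3.} The solutions $U_\e$ satisfy $\|L(U_\e-U_{\e'})\|_k=O(\e+\e')$ for each $k$. Step 2 with $\e=0$ shows that they converge in all norms as $\e\to0$. The limit is the required solution. Uniqueness follows from Lemma \ref{l1}.
\end{proof}

We now use the equations to improve the behavior at the edges.

\begin{theorem}\label{thlin}
Assume \eqref{coef}. For each $f\in\cZ_0$ there is a unique $U\in\cY_0$ with $LU=f$. For an absolute constant $r$ and all $k$,
$$|U|_k\le e^{c_k(1+T)}\big(|f|_{k+r}+|a|_{k+r}|f|_r\big),\qquad c_k=c_k(c_0,t_0,|a|_r).$$
\end{theorem}
\begin{proof}
Let $U$ be given by Proposition \ref{p1}. Then $U_\vt$ and $|D|\vp$ belong to $s\cH^0\subset\cH^1$ and vanish at the edges. In particular $U\in\cH^2$.

Suppose that $U\in\cH^j$, where $2\le j\le4$. Since $\zeta$ is odd and $\zeta_\vt=0$ at the edges, (H4) gives $\zeta/s^{j-1}\in\cH^1$. By (H3), $\sigma\beta\zeta/s$ and $c\zeta$ lie in $\cH^{j-1}$. The first equation and \eqref{recover} give $\vp_\xi\in\cH^{j-1}$, and hence $\vp\in\cH^{j+1}$. Then $|D|\vp/s\in\cH^{j-1}$ by (H4). The second equation gives $\zeta\in\cH^{j+1}$ in the same way. After three such steps $U\in\cY_0$. Each step is tame, so the estimate follows from \eqref{tame0}.
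\end{proof}

\section{Applications: unsteady ideal jet flow and cavitational flow}

\subsection{Statement of the physical problem and main results}
Let $\Sigma=\{\ld=x+iy:-\pi/2<y<0\}$. We map $\Sigma$ conformally onto the domain of a steady flow. The real axis goes to the free boundary, the line $y=-\pi/2$ to the walls, the ends $x=\pm\infty$ to the edges, and $\ld=0$ to the point at infinity downstream. The complex potential maps the domain onto a strip for a jet, and onto a slit plane for a cavity. After a choice of units it has the following form, where $|\mu|<1$:
\begin{equation}\label{w}
\begin{array}{llll}
\text{jet:}& w=\log(\coth\ld-\mu),& B_0(\xi)=-\xi(1-\mu\xi),& n=1;\\[2pt]
\text{cavity:}& w=\frac12(\coth\ld-\mu)^2,& B_0(\xi)=-\xi^3/(1-\mu\xi),& n=3.
\end{array}
\end{equation}
Here $B_0$ is defined by $V:=1/w'(\ld)=\cosh^2\!\ld\;B_0(\tanh\ld)$, and $n$ is the order of its zero at $0$.

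\begin{definition}[A steady flow]
A steady flow is a conformal map $Z$ of $\Sigma$ with $Z'=e^{i\omega}/V$, where $\omega=\theta+i\tau$ has the following properties.\\
(1) $\omega$ is continuous up to the real axis, and $\tau=0$ there.\\
(2) For large $|x|$, $\omega$ is continuous on $\overline\Sigma$, and it has limits as $x\to\pm\infty$.\\
(3) The walls are $C^2$ near the edges, up to the edges.
\end{definition}

Thus $e^\tau$ is the speed and $\theta$ is the direction of the flow. Condition (2) is the smooth fit condition. By reflection, $\omega$ is holomorphic in $|y|<\pi/2$.

To describe unsteady flows, let $\cK^j=\cH^j_e+i\cH^j_o$ and $\cA^j=\{\vp-i\sH\vp:\vp\in\cH^j_e\}$. For $j\ge1$ both are algebras over $\R$. The elements of $\cA^j$ are power series with real coefficients in $e^{-i\vt}=-\tanh\ld-i\sech\ld$. So they are holomorphic in $\Sigma$ and real on $y=-\pi/2$. Let $\cX$ be the space of $u=(h,G)\in\cA^3\times\cA^5$ such that
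\begin{equation}\label{X}
G_\vt=0\ \text{ at the edges},\qquad h=O(x),\quad \Im h=O(x^n)\ \text{ as }x\to0 .
\end{equation}
The last two conditions say that the normal displacement of the free boundary stays bounded downstream. We use the same letter $\cX$ for functions on $[0,T]$, and for functions independent of $t$. Set
$$\Ld=\ld+h,\qquad z=Z(\Ld),\qquad F=w(\Ld)+G .$$
We call $u$ \emph{admissible} if, at each time, $\Ld$ is injective with nonzero derivative on $\overline\Sigma$, and $|\Im h|<\pi/2$ on $\R$. This is an open condition. It ensures that $Z$ and $w$ continue analytically to $\Ld(\Sigma)$. As in the classical theory, $z$ is required to be only locally injective.

\begin{definition}[A solution to the unsteady problem]
Let $P$ be a smooth, compactly supported function of $(\Ld,t)$. A solution on $[0,T]$ is an admissible $u\in\cX$ such that $\Omega(t)=z(\Sigma,t)$ and the potential defined by $\Phi\circ z=\Re F$ satisfy \eqref{euler}.
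\end{definition}

Every admissible $u$ satisfies the first two equations in \eqref{euler}. We shall see that it also satisfies the Kutta condition. The velocity far downstream, and the flux of a jet, are those of the steady flow.

The pressure in the fluid is $p=\frac12-\Phi_t-\frac12|\nabla\Phi|^2$. Our sign condition is
\begin{equation}\tag{T}\label{T}
\begin{gathered}
\text{the fluid leaves both edges with positive speed, and}\\
\kappa:=-|z_\vt|\,\p_n(p-P)\ \text{ has a positive lower bound on the free boundary.}
\end{gathered}
\end{equation}
For the steady flow $u=0$ we have $-\p_np=K=\theta_x|V|$ and $\kappa=\theta_\vt$. Condition \eqref{T} then says that the curvature $K$ is positive, is of exact order $\ell^{-1/2}$ at the edges, and is of exact order $e^{-\ell}$ (jet) or $\ell^{-3/2}$ (cavity) downstream.

The data $(u_0,P)$ are \emph{compatible} if there is an admissible $u^a\in\cX$ with $u^a(0)=u_0$ that satisfies \eqref{euler} to infinite order at $t=0$. This condition is necessary for a solution to exist. The data determine the Taylor coefficients $\p_t^ju^a(0)$ (Remark \ref{rjet}), so \eqref{T} makes sense at $t=0$. We say that compatible data \emph{converge} if each Taylor coefficient converges in $\cX$ and the pressures converge in $C_c^\infty$.

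\begin{theorem}\label{th1}
Fix a steady jet or cavitational flow.\\
(1) If $(u_0,P)$ is compatible and \eqref{T} holds at $t=0$, then for some $T>0$ there is a solution $u$ on $[0,T]$ with $u(0)=u_0$, and it satisfies \eqref{T}.\\
(2) A solution satisfying \eqref{T} on $[0,T]$ is the only solution with its data.\\
(3) If compatible data converge to the data of such a solution $u$, then the corresponding solutions eventually exist on $[0,T]$ and converge to $u$ in $\cX$.\\
(4) Suppose that the steady flow satisfies \eqref{T}. Let $u_0=0$ and $P=\e P_1$, where $P_1$ vanishes for $t\le0$. For small $\e>0$, the solution exists for $0\le t\le c_1\log(1/\e)$, with $c_1>0$ independent of $\e$. On each fixed time interval, $u=\e u^1+O(\e^2)$ in $\cX$, where $u^1$ solves the linearized problem.
\end{theorem}

With $P=0$, the linearization at the steady flow is \eqref{lin} with $a=(B_0,B_0,\theta_\vt,0)$; see Proposition \ref{plin}. That is,
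\begin{equation}\label{lin0}
\vp_t+B_0\Big(\vp_\xi+\theta_\vt\frac\zeta s\Big)=0,\qquad \zeta_t+B_0\Big(\zeta_\xi-\frac{|D|\vp}s\Big)=0 .
\end{equation}
Here $\vp$ is the trace of the perturbation potential $\phi$, and $\zeta\operatorname{sgn}V$ is the normal displacement. The energy is
$$\cE=\int_\Omega|\nabla\phi|^2+\int_\Gamma K\zeta^2d\ell=\int_0^\pi\big(\vp|D|\vp+\theta_\vt\zeta^2\big)\,d\vt ,$$
where $\ell$ is measured from the edge along each free streamline.

\begin{theorem}\label{th2}
Suppose that the steady flow satisfies \eqref{T}.\\
(1) Every solution of \eqref{lin0} in $C^\infty([0,\infty);E_1)$ satisfies $d\cE/dt\le\int_\Gamma K'(\ell)\zeta^2d\ell$, with equality for jets.\\
(2) Assume $K'\le0$. Then the solution operator extends uniquely to all data of finite energy, with $\vp$ taken modulo constants, and $\cE$ is nonincreasing. For every such solution, the energy contained in any bounded subset of the plane tends to zero as $t\to\infty$.\\
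(3) Assume Brillouin's condition, $\tau\le0$ in $\Sigma$. Then $K'\le0$ for every cavitational flow, and for every jet with $\mu=0$. This includes every symmetric jet.
\end{theorem}

\begin{remark}
Suppose that $\theta$ is bounded, and that its boundary value on $y=-\pi/2$ is nondecreasing and not constant. The Poisson formula gives $\omega'=\frac1\pi\int\sech(\ld-x')\,d\theta(x')$. Hence $\theta_\vt\ge\frac1\pi\int e^{-|x'|}d\theta(x')>0$ on $\R$, and $\tau_y=\theta_x>0$ in $\Sigma$. So both \eqref{T} and Brillouin's condition hold. This covers the slit in a plane wall, Borda's mouthpiece, convergent nozzles bounding a convex region, the flat plate at any nonzero incidence, and obstacles concave to the stream.

Condition \eqref{T} is a real restriction. Since $\int_0^\pi\theta_\vt\,d\vt$ is the difference of the flow angles at the two edges, it fails for a nozzle with parallel lips.
\end{remark}

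\begin{remark}
No compatibility condition has to be checked in Theorem \ref{th1}(4). It describes a steady flow disturbed by an arbitrary weak pulse of pressure. The states reached after the pulse are compatible data for the problem with $P=0$.
\end{remark}

\subsection{Reformulation of the free boundary problem}
We first describe the steady flow near the edges.

\begin{lemma}\label{lom}
There are real constants $\omega_1,\omega_2$ such that
$$\omega'=(\omega_1+\omega_2\tanh\ld)\sech\ld+\omega_*,$$
where $\omega_*$ is real on $\R$ and is $O(e^{-2|x|})$ in each strip $|y|\le y_0<\pi/2$.
\end{lemma}
\begin{proof}
Consider $x\to+\infty$, and subtract a constant so that $\theta\to0$. Since $|Z'|=O(e^{-2x})$ and the wall is $C^2$, the boundary value $\theta_b$ of $\theta$ on $y=\pm\pi/2$ is $O(e^{-2x})$. For a large $x_0$, put
$$\omega_0(\ld)=\frac1\pi\int_{x_0}^\infty\sech(\ld-x')\,\theta_b(x')\,dx' .$$
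In the half-strip $x>x_0$, $|y|<\pi/2$, the function $\Re(\omega-\omega_0)$ is bounded, harmonic and even in $y$. It vanishes on $y=\pm\pi/2$. So $\omega-\omega_0$ is a real series in $e^{-\ld},e^{-3\ld},\dots$. Since $\sech\ld-2e^{-\ld}=O(\min\{e^{-x},e^{-3x}\})$ for $|y|\le y_0$, we get $\omega=Ce^{-\ld}+O(e^{-2x})$ with $C$ real. The same argument applies as $x\to-\infty$, and Cauchy's estimates complete the proof.
\end{proof}

From now on, all functions are evaluated for real $x$. Let $u$ be admissible, and write $\omega$, $\omega'$, $\tau$ for their values at $\Ld$. We have
$$\sech\Ld=\frac s{\cosh h+\xi\sinh h},\qquad \tanh\Ld=\frac{\xi\cosh h+\sinh h}{\cosh h+\xi\sinh h},$$
and $\Im h\in\cH_o^3\subset\cO^1$. Lemma \ref{lom} therefore gives
\begin{equation}\label{om}
\omega'\in s\cK^3+\cO^2+i\,\cO^3,\qquad \tau=\Im h\int_0^1\Re\omega'(x+\Re h+i\varrho\Im h)\,d\varrho\in\cH^3_e .
\end{equation}
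Here we used that $\omega_*$ is real on $\R$, so its imaginary part at $\Ld$ has the extra factor $\Im h$. By \eqref{X}, (H4) and (H5), the functions
$$N=\frac{V(\Ld)}{V\Ld_x},\qquad g=\frac{G_x}{\Ld_x},\qquad M=1+V(\Ld)g=1+NB_0G_\xi$$
belong to $\cK^3$. The function $N$ has no zeros, and it equals $e^{\pm2h}>0$ at the edges. If $q$ is the complex velocity, then
\begin{equation}\label{zq}
z_x=\frac{e^{i\omega}}{VN},\qquad \bar q=\frac{F_x}{z_x}=e^{-i\omega}M,\qquad \frac q{z_x}=Ve^{2\tau}N\overline M,\qquad \frac{z_t}{z_x}=\frac{h_t}{\Ld_x}.
\end{equation}
The first two formulas show that the Kutta condition holds. At an edge $M$ is real, and it is the velocity with which the fluid leaves the wall.

The dynamic and kinematic conditions in \eqref{euler} become $\cF(u)=(\cF_1,\cF_2)=0$, where
\begin{align*}
\cF_1&=\Re(F_t-\bar qz_t)+\tfrac12(|q|^2-1)+P=\Re(G_t-gh_t)+\tfrac12\big(e^{2\tau}|M|^2-1\big)+P(\Ld,t),\\
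\cF_2&=\frac1V\Im\frac{z_t-q}{z_x}=\frac{s^2}{B_0}\Im\frac{h_t}{\Ld_x}-e^{2\tau}\Im(N\overline M).
\end{align*}
By \eqref{X}, $\Im(h_t\overline{\Ld_x})=O(x^n)$, so the division by $B_0$ is allowed. Thus $\cF$ takes values in $\cZ$. It is built from (H1)--(H5) and from compositions with $\omega_*$ and $P$, which obey the usual tame estimates in weighted supremum norms. Hence $\cF$ is smooth, and $\cF$ and its derivatives are tame.

\subsection{The linearized problem}
For a variation $\dot u=(\dot h,\dot G)\in\cX$, define the good unknown $\cJ\dot u=(\vp,\zeta)$ by
$$\eta=\frac{\dot h}{\Ld_x}=\eta_1+iV\zeta,\qquad \dot G-\eta G_x=\vp+i\psi .$$
Both functions are holomorphic in $\Sigma$, so $\psi=-\sH\vp$. We have $\Im\eta=O(x^n)$, $\zeta\in s^2\cH^3_o$ and $\eta G_x\in s^2\cK^3$. Hence $\cJ$ maps $\cX$ into $\cY$.

Conversely, let $(\vp,\zeta)\in\cY$. Then $V\zeta=B_0\zeta/s^2\in\cH^3_o$. There is a unique $\eta\in\cA^3$ with imaginary part $V\zeta$ and $\eta|_{x=0}=0$, and this determines $\dot u\in\cX$. So $\cJ=\cJ(u):\cX\to\cY$ is an isomorphism, and both $\cJ$ and $\cJ^{-1}$ are tame.

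\begin{remark}\label{rjet}
The formulas for $\cF$ show that $\cF(u)-\cJ(u)u_t$ contains no time derivatives. Since $\cJ$ is injective at each time, the equations determine every $\p_t^ju(0)$ from $u_0$ and $P$.
\end{remark}

\begin{proposition}\label{plin}
For every admissible $u$,
\begin{equation}\label{linz}
\cF'(u)\dot u=L\cJ\dot u+Q(u)(\cF(u),\dot u).
\end{equation}
Here $Q(u)$ is bilinear and tame, and $L$ has the form \eqref{lin}. Its coefficients $B,\beta\in\cH^3_e$ and $\sigma,c\in\cH^1_e$ are continuous tame functions of $u$. At any time when $\cF(u)=0$, the sign conditions in \eqref{coef} are equivalent to \eqref{T}. For $u=0$ and $P=0$, we have $a=(B_0,B_0,\theta_\vt,0)$.
\end{proposition}
\begin{proof}
{\bf Step 1.} Define real functions $b$ and $\mathfrak e=V\cF_2$ by $(q-z_t)/z_x=b-i\mathfrak e$. Let $\cD=\p_t+(b-i\mathfrak e)\p_x$, so that $\cD z=q$. Put $W=\vp+i\psi$ and $\nu=V\zeta$. Then
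$$\dot z=\eta z_x,\qquad \dot F=W+\bar q\dot z,\qquad \dot{\bar q}=W_x/z_x+\eta\bar q_x .$$
Substituting into the first expression for $\cF_1$ gives
$$\dot\cF_1=\Re\big(\cD W+\eta z_x\cD\bar q\big)+\nabla P\cdot(\eta\Ld_x).$$
This computation is local in $x$. With $W=0$ and $\eta=1$, it shows that the coefficient of $\eta_1$ is $\p_x\cF_1$. Hence
\begin{equation}\label{F1}
\dot\cF_1=\vp_t+b\vp_x+k\nu+\big(\mathfrak e\psi_x+\eta_1\p_x\cF_1\big),\qquad k=-\Im(z_x\cD\bar q)+\nabla P\cdot(i\Ld_x).
\end{equation}
Similarly, $\dot{\mathfrak e}=\Im\big((\cD\dot z-\dot q)/z_x\big)$ and $\cD z_x=q_x-(b-i\mathfrak e)_xz_x$. Therefore
\begin{equation}\label{F2}
\dot{\mathfrak e}=\nu_t+b\nu_x+\Big(2\Re\frac{q_x}{z_x}-b_x\Big)\nu+\frac{\psi_x}{|z_x|^2}+\big(\eta_1\mathfrak e_x-\mathfrak e\,\p_x\eta_1\big).
\end{equation}
Divide \eqref{F2} by $V$, and use $\psi_x=-s|D|\vp$. With $\rho=e^{2\tau}|N|^2>0$, we obtain \eqref{linz}, where
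\begin{gather*}
B=s^2b,\qquad \beta=\rho B_0,\qquad \sigma=\frac k{s\rho},\qquad c=b\frac{V_x}V-b_x+2\Re\frac{q_x}{z_x},\\
Q=\Big(\eta_1R\cF_1+B_0\psi_\xi\cF_2,\ \ \eta_1R\cF_2+\Big(\eta_1\frac{V_x}V-R\eta_1\Big)\cF_2\Big).
\end{gather*}
The function $\xi V_x/V$ is smooth in $\xi\in[-1,1]$. Also $\eta_1$ vanishes at $x=0$, and $\psi_\xi\in\cH^3_o$. So $Q$ is tame with values in $\cZ$.

{\bf Step 2.} We check the regularity of the coefficients. Clearly $\rho,\beta\in\cH^3_e$. By \eqref{zq}, $b=Vm-\gamma$, where $m=e^{2\tau}\Re(N\overline M)$ and $\gamma=\Re(h_t/\Ld_x)$. Both lie in $\cH^3_e$, and $\gamma$ vanishes at $x=0$. Thus
$$B=B_0m-s^2\gamma\in\cH^3_e,\qquad b\frac{V_x}V-b_x=\gamma_x-\gamma\frac{V_x}V-B_0m_\xi\in\cH^1_e .$$
Next,
$$\Re\frac{q_x}{z_x}=\frac{B_0e^{2\tau}}{s^2}\,\Re\big(N\overline M_x+iN\overline{M\omega'\Ld_x}\big).$$
By \eqref{om}, the last real part lies in $\cH^3_e$ and vanishes at the edges. Applying (H4) twice gives $c\in\cH^1_e$.

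To compute $k$, write $\cD=\big(\p_t-(h_t/\Ld_x)\p_x\big)+Ve^{2\tau}N\overline M\p_x$. The first operator annihilates holomorphic functions of $\Ld$. Since $\bar q=e^{-i\omega}(1+V(\Ld)g)$, we find
$$k=e^{2\tau}\big(|M|^2\Re(\omega'\Ld_x)-\Im(\overline MM_x)\big)-\Im(g_t\Ld_x-g_xh_t)+\nabla P\cdot(i\Ld_x).$$
By \eqref{om}, $k\in\cH^3_o+\cO^2$. Hence $\sigma\in\cH^1_e$. All these operations are tame, and the formulas give the stated coefficients when $u=0$ and $P=0$.

Finally, $B=B_0NM$ at the edges, so $\xi B<0$ there exactly when $M>0$. If $\cF(u)=0$, then $\cD$ is the material derivative and $\cD q=-\nabla p$. The outer normal is $iz_x/|z_x|$, so $k/s=\kappa$. This proves the equivalence with \eqref{T}.
\end{proof}

\subsection{The existence of the unsteady flow}
We first construct smoothing operators $S_\varrho$, $\varrho\ge1$, on $\cX_0$. Take a Schwartz function $\chi$ supported in $[0,\infty)$, with integral one and all higher moments zero. Take a cutoff $\chi_0$ equal to one near $0$. Convolve with $\varrho\chi(\varrho t)$ in $t$, and with $\varrho\chi(\varrho x)\chi_0(x)$ in $x$. This preserves the spaces $\cA^j$, the condition at the edges, and vanishing for $t\le0$. The finitely many conditions at $x=0$ in \eqref{X} are bounded on $H^3$, so we restore them by a fixed projection with smooth correction terms. Then
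$$|S_\varrho v|_{k+l}\le C\varrho^l|v|_k,\qquad |v-S_\varrho v|_k\le C\varrho^{-l}|v|_{k+l},$$
with constants independent of $T$.

\begin{lemma}\label{NM}
Let $r\ge1$ and $0<\delta\le1$. Let $\cG:\{v\in\cX_0:|v|_r\le\delta\}\to\cZ_0$ be $C^2$, and let $\Psi(v):\cZ_0\to\cX_0$ be linear. Suppose that, with $2\le C_0\le C_1\le\cdots$,
\begin{gather*}
|\cG(v)|_k\le C_k(1+|v|_{k+r}),\qquad |\Psi(v)f|_k\le C_k(|f|_{k+r}+|v|_{k+r}|f|_r),\\
|\cG'(v)d|_0\le C_0|d|_r,\qquad |\cG''(v)(d,d)|_0\le C_0|d|_r^2,\\
|\cG'(v)\Psi(v)f-f|_0\le C_0|\cG(v)|_r|f|_r .
\end{gather*}
There is $m=m(r,t_0)$ with the following property. If $\epsilon=|\cG(0)|_0\le(\delta/C_m)^m$, then $\cG$ has a zero $v$ with $|v|_k\le C_k'\epsilon^{4/5}$ for all $k$. The constants $C_k'$ depend only on $r$, $t_0$ and the sequence $(C_j)$.
\end{lemma}
\begin{proof}
Assume $\epsilon>0$. Let $\varrho_0=1/\epsilon$, $\varrho_{j+1}=\varrho_j^{3/2}$, $v_0=0$, and
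$$f_j=\cG(v_j),\qquad d_j=\Psi(v_j)f_j,\qquad v_{j+1}=v_j-S_{\varrho_j}d_j .$$
We prove by induction that $|v_j|_{2r}\le\delta$ and $|f_j|_0\le\varrho_j^{-1}$. Assume this up to the index $j$.

For $i\le j$ we have $|d_i|_k\le C_k'(1+|v_i|_{k+2r})$. Hence $1+|v_{i+1}|_k\le C_k'\varrho_i^{2r}(1+|v_i|_k)$ for $k\ge2r$. Since $\varrho_0\cdots\varrho_{j-1}\le\varrho_j^2$, and $\varrho_j$ grows faster than any geometric sequence, it follows that
$$|f_j|_k+|d_j|_k\le C_k'\varrho_j^{5r}\quad\text{for all }k .$$
The exponent is independent of $k$. Interpolating with $|f_j|_0\le\varrho_j^{-1}$ gives $|f_j|_k\le C_k'\varrho_j^{-9/10}$. Then $|d_j|_0\le C\varrho_j^{-9/10}$, and a second interpolation gives $|d_j|_k\le C_k'\varrho_j^{-4/5}$. Summing over the steps, we get $|v_{j+1}|_k\le C_k'\varrho_0^{-4/5}$. Thus $|v_{j+1}|_{2r}\le\delta$ if $\varrho_0$ is large. By Taylor's formula,
$$|f_{j+1}|_0\le C\big(|f_j|_r^2+|d_j-S_{\varrho_j}d_j|_r+|d_j|_r^2\big)\le C\varrho_j^{-8/5}\le\varrho_{j+1}^{-1},$$
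again if $\varrho_0$ is large. This completes the induction, and $v_j$ converges in every norm to the required zero.

The induction uses only finitely many $k$. For these, the geometric factor $(C_k')^j$ is at most $\varrho_j$ once $\varrho_0\ge C_k'$. All the other constants are polynomial in the corresponding $C_k$. This gives the stated form of the smallness condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(1), (3), (4)]
(1) Extend $u^a$ smoothly to negative times. By Proposition \ref{plin}, its coefficients satisfy \eqref{coef} on $[-t_0,t_0]$ for some $t_0>0$. For $T\le t_0$ and small $v\in\cX_0$, put $\cG(v)=\cF(u^a+v)$ for $t\ge0$, and $\cG(v)=0$ for $t\le0$. Compatibility gives $\cG(v)\in\cZ_0$.

If $r$ is large and $\delta$ is small, then $u^a+v$ is admissible and satisfies \eqref{coef} uniformly for $|v|_r\le\delta$. Put $\Psi(v)=\cJ^{-1}L^{-1}$, with both operators taken at $u^a+v$. Theorem \ref{thlin} and Proposition \ref{plin} give the hypotheses of Lemma \ref{NM}, with constants independent of $T\le t_0$. Since $|\cG(0)|_0\to0$ as $T\to0$, the lemma gives a solution for small $T$.

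(3) By Borel's construction, we add to $u$ functions that tend to zero in $\cX$, so as to obtain approximate solutions $u^a$ for the new data on $[0,T]$. Then $|\cG(0)|_0\to0$, while the constants $C_k$ stay bounded. Lemma \ref{NM} gives both existence and convergence.

(4) Take $u^a=0$. Then $\delta$ is independent of $T$, $C_k\le e^{c_k(1+T)}$, and $|\cG(0)|_0\le C\e$. So Lemma \ref{NM} applies for $T\le c_1\log(1/\e)$. For fixed $T$, it gives $u=O(\e^{4/5})$ in every norm. With $L$ and $\cJ$ taken at the steady flow, Taylor's formula gives
$$L\cJ u=(-\e P_1,0)+\mathcal R,\qquad |\mathcal R|_k\le C_k(|u|_{k+r}^2+\e^2).$$
Theorem \ref{thlin} first gives $u=O(\e)$. It then gives $u=\e\cJ^{-1}L^{-1}(-P_1,0)+O(\e^2)$.
\end{proof}

\subsection{The uniqueness of the unsteady flow}
\begin{proof}[Proof of Theorem \ref{th1}(2)]
Let $u+d$ be another solution with the same data. By Remark \ref{rjet}, $d$ vanishes to infinite order at $t=0$, so it extends by zero to an element of $\cX_0$. Let $t_1$ be the largest time such that $d=0$ for $t\le t_1$, and suppose that $t_1<T$. Take all norms on $[-t_0,t_1+\delta]$, with $\delta$ small.

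Since $\cF(u)=0$, \eqref{linz} gives $\cF'(u)d=L\cJ d$. Theorem \ref{thlin}, Taylor's formula and \eqref{interp} give, for a fixed $r$,
$$|d|_0\le C|\cF'(u)d|_r\le C|d|_{2r}^2\le C|d|_0|d|_{4r},$$
with $C$ independent of $\delta$. But $|d|_{4r}\to0$ as $\delta\to0$. Hence $d=0$ up to the time $t_1+\delta$, which contradicts the choice of $t_1$.
\end{proof}

\subsection{The stability of the steady flow}
\begin{proof}[Proof of Theorem \ref{th2}]
(1) The coupling terms cancel as in Lemma \ref{l1}. By \eqref{zeta},
$$\frac{d\cE}{dt}=\int_0^\pi(\theta_xV)_\vt\,\zeta^2\,d\vt-\int_\T sB_0\,v\,\sH v\,d\vt,\qquad v=\vp_\xi .$$
For $x<0$ we have $\theta_xV=K$, and $\ell$ increases with $\vt$. For $x>0$ both signs are reversed. So the first integral is $\int_\Gamma K'\zeta^2d\ell$.

For a jet, $sB_0$ has frequencies at most $3$, and the second integral vanishes by \eqref{freq}. For a cavity, write $\mu=-2\varrho/(1+\varrho^2)$ with $|\varrho|<1$. Then
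$$sB_0=\frac{(1+\varrho^2)\cos^3\vt\sin\vt}{1-2\varrho\cos\vt+\varrho^2}=\frac{(1+\varrho^2)^4}8\sum_{j\ge4}\varrho^{j-4}\sin j\vt+(\text{frequencies at most }3).$$
By \eqref{freq},
$$\int_\T sB_0\,v\,\sH v\,d\vt=\frac{\pi(1+\varrho^2)^4}{16}\Big(\sum_{j\ge2}\varrho^{j-2}v_j\Big)^2\ge0 .$$

(2) We first show that the initial values of the solutions in (1) are dense in $E$. The space $E_2$ is dense, being the domain of a generator. By mollification, so is the set of $U_0$ with $R^lU_0\in E_1$ for all $l$. Let $\chi_\delta(t)$ increase smoothly from $0$ to $1$ on $[0,\delta]$, and solve $LU=\chi_\delta'U_0$ by Proposition \ref{p1}. Then $L(U-\chi_\delta U_0)=-\chi_\delta AU_0$, so $\|U(\delta)-U_0\|=O(\delta)$. For $t\ge\delta$, $U$ solves \eqref{lin0}. This proves the density. By (1), the solution operator extends as a contraction, and it is enough to prove decay for smooth solutions.

For a smooth solution, $U_t$ and $U_{tt}$ also solve \eqref{lin0}. By (1) the three energies are bounded, and
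$$\int_0^\infty\!\!\int_\Gamma|K'|\big(\zeta^2+\zeta_t^2+\zeta_{tt}^2\big)\,d\ell\,dt<\infty .$$
Hence $\int_\Gamma|K'|(\zeta^2+\zeta_t^2)\,d\ell\to0$. On each free streamline $K$ is analytic and not constant, so $K'\ne0$ almost everywhere. Thus $\zeta$ and $\zeta_t$ tend to zero weakly in $L^2(\T)$. Write \eqref{lin0} as
\begin{equation}\label{last}
B_0\vp_\vt=-s\vp_t-B_0\theta_\vt\zeta,\qquad B_0|D|\vp=s\zeta_t+B_0\zeta_\vt .
\end{equation}
Let $\tilde\vp$ be $\vp$ minus its mean, and let $\vp_\infty$ be any weak limit point of $\tilde\vp$ in $H^{1/2}$ as $t\to\infty$. By the second equation, $|D|\vp_\infty$ is supported at $\vt=\pm\pi/2$. It belongs to $H^{-1/2}$, so it is zero. Therefore $\tilde\vp\to0$ weakly.

Integrating the first equation against $s$ shows that $\int s^2\vp_t$ is bounded. So $\vp_t$ is bounded in $L^2$, and $B_0\tilde\vp$ is bounded in $H^1$. The commutator $[B_0,|D|]$ is bounded on $L^2$, so the second equation in \eqref{last} shows that $B_0\zeta$ is bounded in $H^1$. By compactness, $B_0\tilde\vp\to0$ in $H^{1/2}$ and $B_0\zeta\to0$ uniformly. The function $B_0$ vanishes only at the point at infinity downstream. The local estimate for the harmonic extension now gives the decay of the energy on bounded sets.

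(3) Regard $\omega$ as a function of $\xi=\tanh\ld$. It maps the lower half-plane into itself and is real on $(-1,1)$. The integral representation of such functions \cite{Do} gives a finite measure $\mathfrak m\ge0$ on $[-1,1]$ with
$$\omega(\xi)=\omega(0)+\int\frac{\xi\,d\mathfrak m(\varrho)}{1-\varrho\xi}.\qquad\text{Hence}\qquad K=|B_0|\,\theta_\xi=\int\frac{|B_0(\xi)|}{(1-\varrho\xi)^2}\,d\mathfrak m(\varrho).$$
For a cavity, the integrand is
$$\frac{|\xi|}{1-\mu\xi}\Big(\frac{|\xi|}{1-\varrho\xi}\Big)^2 ,$$
and each factor increases with $|\xi|$ on both sides of $0$. For a jet with $\mu=0$, the integrand is $|\xi|/(1-\varrho\xi)^2$. It has the same property, because the derivative of $\xi/(1-\varrho\xi)^2$ is $(1+\varrho\xi)/(1-\varrho\xi)^3>0$. Since $|\xi|$ decreases downstream, $K'\le0$. Finally, $\mu=0$ means that the two edges lie on the same equipotential line, which is true for a symmetric jet.
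\end{proof}

\end{document}
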